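\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}
\newtheorem{thm}{Theorem}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{question}{Question}
\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\A{\mathcal{A}}
\def\cL{\mathcal{L}}
\def\g{\mathfrak{g}}
\def\gtop{g_{\rm top}}
\def\gs{g_{\rm smooth}}
\def\gst{g_{\Z}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\SO}{SO}
\title{On traces, satellites and the topological slice genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that knots with diffeomorphic traces can have different topological slice genera. In particular, the topological slice genus can exceed the shake genus, and the zero-surgery of a knot does not determine its topological concordance class up to orientation. We also disprove the conjecture of Feller, Miller and Pinz\'on-Caicedo that the satellite inequality for the algebraic genus holds for the topological slice genus. Both results come from an obstruction that counts flat $\SO(3)$--connections on a topological four-manifold modulo two.
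\end{abstract}
\maketitle

\section{Introduction}
In this paper we use flat $\SO(3)$--connections to bound from below the \emph{topological slice genus} $\gtop(K)$ of a knot $K$, the least genus of an oriented locally flat surface in $B^4$ with boundary $K$. The resulting bound is not determined by the zero-surgery of $K$. It is not even determined by the \emph{trace} $X(K)$, the 4--manifold obtained by attaching a $0$--framed 2--handle to $B^4$ along $K$.

\begin{thm}\label{thm:trace}
There are infinitely many pairs of knots $K,K'$ such that $X(K)$ and $X(K')$ are diffeomorphic, and
\[ \gtop(K)=\gs(K)=1,\qquad \gtop(K')\geq 2. \]
\end{thm}

The knots $K'$ are satellites. Write $U$ for the unknot. For $n\geq1$, write $K_n$ for a twist knot with Alexander polynomial $nt-(2n-1)+nt^{-1}$. It has genus one, unknotting number one and signature $\pm2$. For example, $K_2$ is the knot $5_2$.

\begin{thm}\label{thm:sat}
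There is a pattern $P$ of winding number one such that $P(U)$ is ribbon and $\gtop(P(K_n))=2$ for all $n\equiv 2\pmod{15}$. In particular,
\[ \gtop(P(5_2))>\gtop(P(U))+\gtop(5_2). \]
\end{thm}

Our method detects a gap of one, and it needs $P(U)$ to be knotted. It leaves the following questions open.

\begin{question}
Is $\gtop(K')-\gtop(K)$ bounded as $K,K'$ range over all pairs of knots with diffeomorphic traces?
\end{question}
\begin{question}
Does $\gtop(P(K))\leq\gtop(K)$ hold whenever $P(U)=U$?
\end{question}

\subsection{The algebraic genus and the satellite conjecture}
Feller and Lewark introduced the algebraic genus as an upper bound for $\gtop$ that depends only on the Seifert form \cite{FL1}. They later proved that for knots it equals the $\Z$--slice genus $\gst$, the least genus of a locally flat surface whose complement has fundamental group $\Z$ \cite{FL2}. Feller, Miller and Pinz\'on-Caicedo \cite{FMP} (see also McCoy \cite{McCoy}) found that
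\[ \gst(P(K))\leq \gst(P(U))+\gst(K) \]
for all patterns $P$ and all knots $K$. They conjectured the same inequality for $\gtop$, and showed that the bounds from Levine-Tristram and Casson-Gordon signatures cannot contradict it. Theorem~\ref{thm:sat} disproves their conjecture.

\subsection{Traces, shake genus and concordance}
Three sources of lower bounds for $\gtop$ are listed in \cite[Section~7]{FL1}: the Seifert form \cite{Taylor}, Casson-Gordon invariants \cite{Gilmer}, and $L^2$--signatures \cite{Cha}. All three are read off from the zero-surgery $\partial X(K)$, so none of them can prove Theorem~\ref{thm:trace}.

The \emph{shake genus} of $K$ is the least genus of a closed surface representing a generator of $H_2(X(K))$. It has a smooth and a locally flat version. Piccirillo proved that $\gs$ is not a trace invariant, and hence that it differs from the smooth shake genus \cite{Pic}; compare \cite[Problem~1.41]{Kirby}. Yasui \cite{Yasui}, and Miller and Piccirillo \cite{MP}, found knots with the same zero-surgery that are not smoothly concordant for any choice of orientations. This disproved a conjecture of Akbulut and Kirby \cite[Problem~1.19]{Kirby}. These results rest on invariants that obstruct only smooth surfaces. In the locally flat setting, Feller, Park and Powell showed that $\gst$ does agree with the corresponding shake genus \cite{FPP}. Theorem~\ref{thm:trace} settles the locally flat versions of both questions.

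\begin{corollary}
There are knots whose topological slice genus exceeds their smooth, and hence their topological, shake genus. There are knots with diffeomorphic zero-surgeries that are not topologically concordant for any choice of orientations.\qed
\end{corollary}

\subsection{An obstruction from flat connections}
Let $L_1$ and $L_2$ be lens spaces whose fundamental groups have orders $3$ and $5$ and generators $a_1$ and $a_2$. Set
\[ M=L_1\#L_2\#{-L_1}\#{-L_2},\qquad \gamma=a_1a_2a_1^{-1}a_2^{-1}\in\pi_1(M). \]
For a 4--manifold $Y$, let $\lambda$ denote the intersection form on $\pi_2(Y)$ with values in $\Z[\pi_1(Y)]$. A \emph{character} is a homomorphism to $\SO(2)$.

\begin{thm}\label{thm:obs}
Let $Y$ be a compact connected oriented topological 4--manifold with boundary $M$. Suppose that $H_1(Y)$ is finite of odd order, and that some character of $H_1(M)$ of order $15$ extends to $H_1(Y)$. Let $r=b_+(Y)$. Then there are no $v_0,v_1,\ldots,v_r\in\pi_2(Y)$ such that
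\begin{enumerate}
\item[(i)] $(\lambda(v_i,v_j))_{1\leq i,j\leq r}$ is a positive definite matrix with integer entries, and
\item[(ii)] $\lambda(v_0,v_0)$ is a positive integer, and $\lambda(v_0,v_i)$ is an integer multiple of $1+\gamma$ for $1\leq i\leq r$.
\end{enumerate}
\end{thm}

Roughly speaking, the flat connections on $Y$ form a surface with an involution, whose fixed points are abelian. Classes as in the theorem would allow us to cut this surface along the locus where $\gamma$ acts as a half-turn, without creating boundary. This would leave a closed surface with an odd number of fixed points, which is impossible.

The counting argument is modeled on that of Fintushel and Stern \cite{FS1,FS2}, and the role of $v_0$ on Donaldson's vanishing theorem for connected sums \cite{Don}. Those arguments use the anti-self-duality equation, and thus a smooth structure. We work in finite dimensions instead. To leading order the curvature is isotropic for the cup product, so a definite part of the flatness equations can be discarded. The same principle underlies the virtual classes of Borisov and Joyce \cite{BJ} and of Oh and Thomas \cite{OT} for Calabi-Yau fourfolds. To pass from satellites to traces we use dualizable patterns, following \cite{Brakes,MP}.

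\subsection{Structure of the paper}
Section~\ref{sec:conn} sets up connections on a simplicial model of $Y$. Theorem~\ref{thm:obs} is proven in Section~\ref{sec:obs}. Theorems~\ref{thm:sat} and~\ref{thm:trace} are deduced from it in Sections~\ref{sec:sat} and~\ref{sec:trace}, respectively.

\section{Simplicial connections---definitions and basic properties}\label{sec:conn}
In this section and the next, $Y$ satisfies the hypotheses of Theorem~\ref{thm:obs}. Since $b_1(Y)=b_3(Y)=0$, its Euler characteristic and signature satisfy
\begin{equation}\label{eq:chi}
\chi(Y)+\sigma(Y)=1+2r.
\end{equation}

\subsection{Characters}
We recall a standard fact about linking forms.

\begin{lemma}\label{lem:link}
Let $W$ be a compact oriented 4--manifold such that $H_1(W)$ is finite and $\partial W$ is a rational homology sphere. Let $Q$ be its intersection form. Identify $H=H_1(\partial W)$ with its character group by the linking form, and let $G\subset H$ consist of the characters that extend to $H_1(W)$. Then $G\subset G^\perp$, and the form induced on $G^\perp/G$ is presented by $\pm Q$. In particular, $|H|=|G|^2\,|\det Q|$.
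\end{lemma}
\begin{proof}
By duality, the characters of $H_1(W)$ correspond to the torsion subgroup $T$ of $H_2(W,\partial W)$, and $G=\partial T$. A character extends if and only if it vanishes on $\ker(H\to H_1(W))=\partial H_2(W,\partial W)$. So this kernel is $G^\perp$, and $G^\perp/G\cong\coker Q$. Finally, the linking number of $\partial x$ and $\partial y$ is, up to a fixed sign, the rational intersection number of $x$ and $y$ modulo $\Z$.
\end{proof}

Let $a_3,a_4$ be the copies of $a_1,a_2$ in $-L_1,-L_2$, so that $\pi_1(M)$ is the free product of the four groups $\langle a_i\rangle$. For $p=3,5$, the $p$--part of the linking form of $M$ is a hyperbolic plane over $\Z/p$. By Lemma~\ref{lem:link} and the hypothesis, the $p$--part of the group of characters that extend over $Y$ is one of its two isotropic lines. After replacing $a_3$ or $a_4$ by its inverse if necessary, we thus have:
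\begin{equation}\label{eq:char}
\text{a character $\psi$ extends over $Y$}\quad\Leftrightarrow\quad \psi(a_3)=\psi(a_1),\ \psi(a_4)=\psi(a_2).
\end{equation}

\subsection{Connections and curvature}
The pair $(Y,M)$ is homotopy equivalent to a finite simplicial pair $(S,S_0)$ \cite{West}. Order the vertices of $S$. Choose a base vertex in $S_0$, a relative fundamental cycle, and a maximal tree of $S$ that contains a maximal tree of $S_0$. Let $e$ be the number of edges that lie neither in $S_0$ nor in the tree.

A \emph{connection} $A$ assigns to each oriented edge $ij$ an element $A_{ij}\in\SO(3)$, such that $A_{ji}=A_{ij}^{-1}$, and $A_{ij}=1$ on the tree. For each triangle $ijk$ with $i<j<k$, set
\[ \Omega_{ijk}=A_{ij}A_{jk}A_{ki},\qquad F(A)_{ijk}=\tfrac12\bigl(\Omega_{ijk}-\Omega_{ijk}^{\top}\bigr)\in\g:=\mathfrak{so}(3). \]
We call $A$ \emph{flat} if all $\Omega_{ijk}$ equal $1$. Flat connections correspond bijectively to homomorphisms $\rho_A\colon\pi_1(Y)\to\SO(3)$. Near a flat connection, $\Omega=1+F+O(|F|^2)$, so there flatness is equivalent to $F=0$.

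Fix $x_1\in S^2$, and set $\theta_1=\theta_3=2\pi/3$ and $\theta_2=\theta_4=4\pi/5$. Let $\A$ be the space of connections that are flat on $S_0$ and send each $a_i$ to the rotation by $\theta_i$ about $x_i$, for some $x_2,x_3,x_4\in S^2$. Then
\[ \A\cong (S^2)^3\times\SO(3)^e \]
is a compact real algebraic manifold of dimension $3e+6$. Let $Z\subset\A$ be the compact set of flat connections.

Let $C^k$ be the space of $\g$--valued functions on the $k$--simplices of $S$ that vanish on $S_0$. An invariant inner product $\langle\,,\rangle$ on $\g$ makes $C^k$ Euclidean. We have $F\colon\A\to C^2$ and $\dim C^1-\dim C^0=3e$.

Each $A\in Z$ defines a local system $\g_A$ by the adjoint action, and a differential $d_A$ on $C^*$ with cohomology $H^*(Y,M;\g_A)$. Evaluating the twisted simplicial cup product on the fundamental cycle gives a quadratic form
\[ q_A(c)=\langle c\cup c\rangle[S,S_0] \]
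on all of $C^2$. On cocycles, $q_A$ is the pull-back of the intersection form on $H^2(Y,M;\g_A)$. Denote the positive and negative indices of the latter by $b_\pm(A)$, and its signature by $\sigma(A)$.

For each $v\in\pi_2(Y)$, fix a simplicial 2--cycle representing it in the universal cover of $S$. On that cover, $\g_A$ is trivialized by parallel transport to the base point. So evaluation on the cycle gives a linear map $\ev_{A,v}\colon C^2\to\g$. For $\xi\in\g$, the functional $\langle\ev_{A,v}(\cdot),\xi\rangle$ on cocycles is the cup product with the Poincar\'e dual of $v\otimes\xi\in H_2(Y;\g_A)$, and
\begin{equation}\label{eq:int}
(v\otimes\xi)\cdot(v'\otimes\xi')=\langle\xi,\rho_A(\lambda(v,v'))\,\xi'\rangle.
\end{equation}
All of $d_A$, $q_A$ and $\ev_{A,v}$ depend continuously on $A\in Z$.

\subsection{The leading term of the curvature}
\begin{definition}
A cochain $c\in C^2$ is \emph{admissible} at $A\in Z$ if $d_Ac=0$, $q_A(c)=0$, and $\ev_{A,v}(c)=0$ for all $v\in\pi_2(Y)$.
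\end{definition}

\begin{lemma}\label{lem:iso}
Let $A_\nu\in\A$ converge to $A\in Z$, and suppose that $F(A_\nu)\neq0$ and $F(A_\nu)/|F(A_\nu)|\to c$. Then $c$ is admissible at $A$.
\end{lemma}
\begin{proof}
The graph of $F/|F|$ is semialgebraic, and $(A,c)$ lies in its closure. By the curve selection lemma \cite[Proposition~8.1.13]{BCR}, there is an analytic arc $A(\tau)$ in $\A$ such that $A(0)=A$ and
\[ F(A(\tau))=\tau^k c(\tau),\qquad k\geq1, \]
where $c(\tau)$ is analytic and $c(0)$ is a positive multiple of $c$. Hence $\Omega\equiv1+\tau^kc(\tau)$ modulo $\tau^{2k}$.

Modulo $\tau^k$, the arc is a flat connection over the ring $\R[\tau]/(\tau^k)$. It therefore has a differential $d$, a cup product satisfying the Leibniz rule, and evaluation maps $\ev_v$ that vanish on coboundaries. These are defined on absolute cochains with values in $\g[\tau]/(\tau^k)$, and they reduce to those of $A$ modulo $\tau$.

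On each 3--simplex $0123$ we have the identity
\[ \Omega_{012}\,\Omega_{023}=A_{01}\Omega_{123}A_{10}\,\Omega_{013}. \]
Read modulo $\tau^{2k}$, it says that $d\,c(\tau)\equiv0$ modulo $\tau^k$.

Next, let $b$ be the absolute 1--cochain $b_{ij}=\dot A_{ij}A_{ij}^{-1}$, where the dot denotes $d/d\tau$. Differentiating $A_{01}A_{12}=\Omega_{012}A_{02}$ gives
\[ b_{01}+A_{01}b_{12}A_{10}=\dot\Omega_{012}\Omega_{012}^{-1}+\Omega_{012}b_{02}\Omega_{012}^{-1}, \]
and thus
\[ d\,b\equiv k\tau^{k-1}c(0)\pmod{\tau^k}. \]
Applying $\ev_v$ yields $\ev_{A,v}(c(0))=0$. Moreover, the 3--cochain $\langle b\cup c(\tau)\rangle$ vanishes on $S_0$ because $c(\tau)$ does. Modulo $\tau^k$, its coboundary is $k\tau^{k-1}\langle c(0)\cup c(0)\rangle$. Evaluating on the relative fundamental cycle yields $q_A(c(0))=0$.
\end{proof}

\subsection{Indices}
Write $\ind q$ for the maximal dimension of a subspace on which a quadratic form $q$ is negative definite. This number is lower semicontinuous in $q$.

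\begin{lemma}\label{lem:lin}
Let $q$ be a quadratic form on a Euclidean space, and let $\phi$ be a linear map from it to another Euclidean space. Then $\ind(q-T|\phi|^2)$ is non-decreasing in $T$, and it equals $\rk\phi+\ind(q|_{\ker\phi})$ for large $T$.
\end{lemma}
\begin{proof}
Monotonicity is clear. A negative definite subspace meets $\ker\phi$ in codimension at most $\rk\phi$, which gives the upper bound. Conversely, for large $T$ the form is negative definite on the sum of a negative definite subspace of $\ker\phi$ and a complement of $\ker\phi$.
\end{proof}

From now on, $d_A$ denotes the differential $C^2\to C^3$.

\begin{lemma}\label{lem:index}
For all $A\in Z$,
\begin{equation}\label{eq:index}
\dim C^2-\rk d_A-b_\mp(A)=3e+\tfrac12\bigl(3\chi(Y)+5\pm\sigma(A)\bigr).
\end{equation}
The function $\sigma(A)$ is locally constant on $Z$. It equals $3\sigma(Y)$ if $\rho_A$ is a character.
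\end{lemma}
\begin{proof}
We use coefficients in $\g_A$. Set $h^i=\dim H^i(Y,M)$ and $\delta=\dim H^1(Y)-\dim H^0(Y)$. We have $h^0=0$, and $h^3-h^4=\delta$ by duality. So $h^2=3\chi(Y)+h^1+\delta$, and
\[ \dim\ker d_A=(3e-h^1)+h^2=3e+3\chi(Y)+\delta. \]
Each of the four free factors of $\pi_1(M)$ has a 2--dimensional space of 1--cocycles. Hence $\dim H^1(M)-\dim H^0(M)=8-3=5$. The radical of the intersection form is the image of $H^1(M)$ in $H^2(Y,M)$. By the exact sequence of the pair, it has dimension $5+h^1-\delta$. Therefore
\[ b_+(A)+b_-(A)=3\chi(Y)+2\delta-5, \]
and \eqref{eq:index} follows.

By Lemma~\ref{lem:lin}, $\rk d_A+b_\mp(A)=\sup_T\ind(\pm q_A-T|d_A|^2)$ is lower semicontinuous on $Z$ for both signs. By \eqref{eq:index}, $\sigma(A)$ is then locally constant.

If $\rho_A$ is a character $\psi$, then $\g_A=\R\oplus\C_\psi$, and $\sigma(A)=\sigma(Y)+2\sigma_\psi(Y)$, where $\sigma_\psi$ is the twisted signature. The difference $\sigma_\psi(Y)-\sigma(Y)$ is the Casson-Gordon signature invariant of $(M,\psi)$ \cite{CG}; see \cite[Chapter~14B]{Wall} for the topological category. This invariant is additive under connected sum, changes sign with the orientation, and is unchanged when the character is inverted. So it vanishes by \eqref{eq:char}.
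\end{proof}

\section{Counting abelian connections}\label{sec:obs}
We need the following parity statement, which goes back to Conner and Floyd \cite{CF}. Superscripts $\pm$ denote the $\pm1$--eigenspaces of an involution.

\begin{lemma}\label{lem:parity}
Let $O$ be a smooth manifold without boundary, equipped with an involution. Let $E$ be an equivariant vector bundle of rank $\dim O-2$ over $O$, and let $s$ be a smooth equivariant section with compact zero set. Suppose that $ds_p\colon T_pO^+\to E_p^+$ is an isomorphism at every fixed zero $p$. Then the number of fixed zeros is even.
\end{lemma}
\begin{proof}
The fixed zeros are isolated in the fixed set, so there are finitely many. In an equivariant chart about each of them, add to $s$ a generic linear map $T_pO^-\to E_p^-$ multiplied by an invariant cut-off function. This does not change $s$ on the fixed set, and it makes $s$ transverse to the zero section near the fixed set. Elsewhere the action is free, so a further compactly supported equivariant perturbation makes $s$ transverse everywhere.

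The zero set is now a closed surface with an involution whose fixed points are isolated. Remove an invariant open disk about each of them. The result is a double cover of a compact surface, and it is non-trivial over every boundary circle. The sum of these circles is null-homologous modulo $2$, so their number is even.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:obs}]
Assume that $v_0,\ldots,v_r$ exist. Let $\iota$ denote conjugation by the half-turn about $x_1$. It acts on $\A$ and $C^2$, and all constructions of Section~\ref{sec:conn} are equivariant.

\emph{Step 1: the wall and the fixed points.}
Let $\beta(A)\in[0,\pi]$ be the angle between $x_1$ and $x_2$. Lift the images of $a_1$ and $a_2$ to unit quaternions. Their commutator has real part
\[ 1-2\sin^2(\pi/3)\sin^2(2\pi/5)\sin^2\beta, \]
which vanishes for some $\beta_0\in(0,\pi/2)$. Set $\A_0=\{\beta\leq\beta_0\}$. On $\partial\A_0=\{\beta=\beta_0\}$, the image of $\gamma$ is a half-turn. There we choose a unit vector $\xi_A\in\g$ that is reversed by this half-turn. We make the choice for one value of $x_2$ and extend it using the rotations about $x_1$. Then $\xi_A$ is continuous and equivariant.

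Set
\[ Z_0=\{A\in Z\cap\A_0\mid\sigma(A)=3\sigma(Y)\},\qquad Z_1=Z_0\cap\partial\A_0. \]
By Lemma~\ref{lem:index}, $Z_0$ is open and closed in $Z\cap\A_0$.

A flat connection fixed by $\iota$ takes values in the centralizer $\mathrm{O}(2)$ of the half-turn. Since $H_1(Y)$ has odd order, it is a character. If it lies in $\A_0$, then $x_2=x_1$, and so $x_3=x_4=x_1$ by \eqref{eq:char}. The fixed points in $Z\cap\A_0$ are thus the extensions of the one character $a_i\mapsto\theta_i$ of $H_1(M)$. Such extensions exist by \eqref{eq:char}. Their number is the order of $\coker(H_1(M)\to H_1(Y))$, which is odd. By Lemma~\ref{lem:index}, they all lie in $Z_0$.

\emph{Step 2: the equations to be discarded.}
For $A\in Z_0$, let $\phi_A=(d_A,\ev_{A,v_1},\ldots,\ev_{A,v_r})$. For $A\in Z_1$, let $f_A=\langle\ev_{A,v_0}(\cdot),\xi_A\rangle$. Consider the forms
\[ Q_A=q_A-T|\phi_A|^2\quad(A\in Z_0),\qquad Q'_A=Q_A-Tf_A^2\quad(A\in Z_1) \]
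on $C^2$. Both vanish on admissible cochains.

By (i) and \eqref{eq:int}, the classes $v_i\otimes\xi$ with $i\geq1$ and $\xi\in\g$ span a positive definite subspace of dimension $3r$. Passing to its orthogonal complement does not change the negative index. So by Lemma~\ref{lem:lin}, \eqref{eq:index} and \eqref{eq:chi}, for large $T$,
\[ \ind Q_A=\rk d_A+3r+b_-(A)=\dim C^2-(3e+4). \]
If $A\in Z_1$, then $\rho_A(1+\gamma)$ is self-adjoint and kills $\xi_A$. By (ii), the class $v_0\otimes\xi_A$ is therefore orthogonal to the above subspace, and it has positive square. Hence $\ind Q'_A=\ind Q_A+1$ for large $T$. By monotonicity in $T$, semicontinuity in $A$ and compactness, one value of $T$ works for all $A$. We fix such a value.

For $A\in Z_0$, let $N_A\subset C^2$ be the sum of the negative eigenspaces of $Q_A$. Its dimension is constant, so it depends continuously on $A$.

For $A\in Z_1$, the form $Q'_A$ is negative definite on $N_A$, and it has index one on the $Q'_A$--orthogonal complement of $N_A$. Let $w_A$ be a unit vector in the negative eigenline of $Q'_A$ restricted to that complement. Then $f_A(w_A)\neq0$. Indeed, otherwise $w_A$ would be $Q_A$--negative and $Q_A$--orthogonal to $N_A$, contradicting $\dim N_A=\ind Q_A$. We choose the sign so that $f_A(w_A)>0$, which makes $w_A$ continuous and equivariant. We now have:
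\begin{enumerate}
\item[(a)] for $A\in Z_0$, the space $N_A$ contains no non-zero admissible cochain;
\item[(b)] for $A\in Z_1$, we have $w_A\notin N_A$, and $N_A+\R w_A$ contains no non-zero admissible cochain.
\end{enumerate}
The pairs $(A,c)$ with $A\in Z_0$ and $c$ an admissible unit cochain form a compact set. So (a) and (b) persist under small changes of $N$ and $w$. By equivariant extension and smooth approximation, we may thus assume the following. The spaces $N_A$ form a smooth equivariant subbundle over a neighborhood of $Z_0$, and $w\colon\A_0\to C^2$ is a smooth equivariant map that vanishes near $\{\beta=0\}$. This does not change the dimensions of the spaces $N_p^\pm$ at fixed points $p\in Z_0$. The bundle $E=C^2/N$ has rank $3e+4=\dim\A-2$.

\emph{Step 3: a section with compact zero set.}
There is a compact invariant neighborhood $B$ of $Z_0$ in $\A_0$ such that
\begin{align*}
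A\in B,\quad F(A)\in N_A&\quad\Rightarrow\quad A\in Z_0,\\
A\in B\cap\partial\A_0,\quad F(A)\in N_A+\R w_A&\quad\Rightarrow\quad A\in Z_1.
\end{align*}
Otherwise, a sequence of counterexamples would converge to a point of $Z_0$. Its curvatures would eventually be non-zero, because $Z_0$ is open in $Z\cap\A_0$. Lemma~\ref{lem:iso}, applied to a subsequence, would then contradict (a) or (b).

For $\varepsilon>0$, let $s$ be the section of $E$ over $B$ given by $F-\varepsilon w$. By the second implication and (b), it has no zero on $\partial\A_0$. By the first implication, it has no zero on the frontier of $B$ in $\A_0$ if $\varepsilon$ is small. So its zero set is a compact subset of the interior $O$ of $B$ in $\A$. Since $w$ vanishes near the fixed set, the fixed zeros of $s$ are precisely the characters found in Step~1.

\emph{Step 4: the derivative at a fixed zero $p$.}
The space $T_pO^+$ consists of the real 1--cochains that vanish on $S_0$ and on the tree. It has dimension $e$, and on it $dF_p$ is the ordinary coboundary map. This map is injective, since $H^1(Y,M;\R)=0$. By Lemma~\ref{lem:iso}, the image of $dF_p$ consists of admissible cochains, so it meets $N_p$ trivially. Hence $ds_p$ is injective on $T_pO^+$.

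The complex $(C^*)^+$ is the untwisted real cochain complex of $(S,S_0)$; write $d^+$ for its differential on 2--cochains. The index of $Q_p$ has attained its limit in Lemma~\ref{lem:lin}, so it has done so on both eigenspaces. Thus
\[ \dim N_p^+=\rk d^++r+b_-(Y)=\rk d^++b_2(Y). \]
It follows that $\dim E_p^+=\dim\ker d^+-b_2(Y)$. This is the dimension of the space of real 2--coboundaries, which is $e$.

So Lemma~\ref{lem:parity} applies, and the number of fixed zeros is even. This contradicts Step~1.
\end{proof}

\section{The topological slice genus of satellites}\label{sec:sat}
We regard a pattern as a link $P=R\cup\eta$ with $\eta$ unknotted. The satellite $P(K)$ is the image of $R$ when a neighborhood of $\eta$ is replaced by the exterior of $K$. The meridian and longitude of $K$ are glued to the longitude and meridian of $\eta$, respectively. Thus $P(U)=R$.

\subsection{The patterns}
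Let $J=T_{2,3}\#T_{2,5}$. Its group has the presentation
\[ \pi=\langle m,y,z\mid mzm=zmz,\ (my)^2m=(ym)^2y\rangle, \]
where $m,y,z$ are meridians. Band together three small meridian disks to obtain a disk whose boundary $\eta$ represents
\[ \eta=mzy^{-1}\in\pi. \]
Then $\eta$ is unknotted and has linking number one with $J$.

The double branched cover of $J$ is of the form $L_1\#L_2$. Its fundamental group consists of the words of even length in $\pi/\langle\langle m^2\rangle\rangle$, and we may take $a_1=mz$ and $a_2=ym$. In this quotient, conjugation by $m$ inverts $a_1$ and $a_2$, and $\eta=a_1a_2m$. Therefore,
\begin{equation}\label{eq:gamma}
m^2=1\qquad\text{and}\qquad\eta^2=a_1a_2a_1^{-1}a_2^{-1}=\gamma.
\end{equation}

For Theorem~\ref{thm:trace}, we need the freedom to modify $J$.

\begin{definition}\label{def:mild}
A framed link $\cL\subset S^3\setminus(J\cup\eta)$ is \emph{mild} if the following hold.
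\begin{enumerate}
\item In $S^3\setminus\eta$, it is a trivial link with framings $\pm1$.
\item In $S^3\setminus J$, its components are null-homotopic. For some choice of base paths, its $\Z[\pi]$--valued linking matrix is a matrix $\Lambda(m)$ over $\Z[m^{\pm1}]$, and $\det\Lambda(-1)$ is coprime to $15$.
\end{enumerate}
\end{definition}

The empty link is mild. By (1), surgery on a mild link $\cL$ turns $J\cup\eta$ into a link $J_\cL\cup\eta$ in $S^3$ with $\eta$ unknotted. We set
\[ P_\cL=(J_\cL\#{-J_\cL})\cup\eta, \]
where the second summand is a local knot. This pattern has winding number one, and $P_\cL(U)$ is ribbon.

\subsection{The lower bound}
\begin{prop}\label{prop:lower}
If $\cL$ is mild and $n\equiv2\pmod{15}$, then $\gtop(P_\cL(K_n))\geq2$.
\end{prop}
\begin{proof}
Assume that $K'=P_\cL(K_n)$ bounds a locally flat surface of genus one in $B^4$. (This includes the slice case, by adding a trivial handle.) Let $W$ be the double cover of $B^4$ branched along this surface. Then $H_1(W)$ is finite of odd order, and $b_2(W)=2$. We enlarge $W$ to a manifold $Y$ that contradicts Theorem~\ref{thm:obs}.

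\emph{Step 1: a cobordism.}
Since $K_n$ has unknotting number one, its exterior arises from a solid torus by $\pm1$--surgery on a null-homotopic curve $\ell$. The equivariant self-linking number of $\ell$ is symmetric and presents the Alexander module, so it equals $\pm\Delta_{K_n}(t)$. We place $\ell$ in a neighborhood of $\eta$. Then $K'$ arises from $R=J\#{-J}$ by surgery on $\ell$, on $\cL$, and on the mirror image of $\cL$ in the summand $-J$.

Let $V$ be $S^3\times[0,1]$ with the corresponding 2--handles attached. It contains the annulus $R\times[0,1]$, which runs from $R$ to $K'$. The core of each handle and a null-homotopy of its attaching circle form a sphere in the complement of this annulus. The null-homotopies for $\ell$, for $\cL$ and for its mirror image can be chosen so that the three corresponding sets of spheres are mutually orthogonal. Let $u$ be the sphere belonging to $\ell$. We glue $B^4$ to the end of $V$ containing $K'$, and orient the union so that $u\cdot u=-1$. Then $\sigma(V)=-1$, because the contributions of $\cL$ and its mirror image cancel, and
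\begin{equation}\label{eq:u}
\lambda(u,u)=(2n-1)-n\eta-n\eta^{-1}.
\end{equation}

Let $\widetilde V$ be the double cover of $V$ branched along the annulus. It is obtained from $M\times[0,1]$ by attaching 2--handles along null-homotopic curves. So $\pi_1(\widetilde V)=\pi_1(M)$, and the lifts of the spheres form a basis of $H_2(\widetilde V)$. Their equivariant intersection numbers are found from those downstairs by keeping only the terms of even length.

Let $v_1$ and $v_0$ be the lifts given by $u$ and $\eta u$, respectively. By \eqref{eq:u} and \eqref{eq:gamma},
\begin{equation}\label{eq:v}
\lambda(v_0,v_0)=\lambda(v_1,v_1)=2n-1,\qquad\lambda(v_0,v_1)=-n(1+\gamma).
\end{equation}
The ordinary intersection form on their span has signature zero and determinant $-D$, where $D=4n-1$.

The lifts of the spheres belonging to $\cL$ have an equivariant intersection matrix $\Theta$ with integer entries, since $m^2=1$. Splitting it into eigenspaces of the deck transformation gives $\det\Theta=\det\Lambda(1)\det\Lambda(-1)=\pm\det\Lambda(-1)$. The mirror image of $\cL$ contributes $-\Theta$. In particular, $\sigma(\widetilde V)=0$.

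\emph{Step 2: the spheres.}
Set $Y=W\cup\widetilde V$. Its boundary is $M$. The group $H_1(Y)$ is a quotient of $H_1(W)$, so it has odd order. Cap off the branch surface in $B^4\cup V$ with a ribbon disk for $R$, whose double branched cover is a rational homology ball. The resulting closed surface is null-homologous, so the signature formula for double branched covers gives
\[ \sigma(W)=\sigma(Y)=2\sigma(V)=-2. \]
Thus $W$ is negative definite, and
\[ r=b_+(Y)=1+b_+(\Theta\oplus-\Theta). \]
Choose $v_2,\ldots,v_r$ spanning a positive definite sublattice of $\Theta\oplus-\Theta$. By \eqref{eq:v}, the classes $v_0,\ldots,v_r$ satisfy (i) and (ii) of Theorem~\ref{thm:obs}.

\emph{Step 3: a character of order $15$ extends.}
The linking form on $H=H_1(\partial W)$ is the orthogonal sum of that of $M$ and the one presented by the intersection form of $\widetilde V$. The second summand is the kernel of $H\to H_1(\widetilde V)=H_1(M)$. Its order $D(\det\Theta)^2$ is coprime to $15$, since $D\equiv7\pmod{15}$. It therefore suffices to show that $3$ and $5$ divide the order of the group $G\subset H$ of Lemma~\ref{lem:link}.

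Suppose that $p\in\{3,5\}$ does not divide $|G|$. Then the $p$--part of $G^\perp/G$ is that of $H$, namely a hyperbolic plane over $\Z/p$. Since the intersection form $Q$ of $W$ has rank two, we get $Q=pQ_0$ for an integral form $Q_0$ that is non-degenerate and isotropic modulo $p$. Hence $-\det Q_0$ is a non-zero square modulo $p$. On the other hand, $Q$ is definite, so Lemma~\ref{lem:link} gives
\[ |G|^2\det Q_0=(15/p)^2(\det\Theta)^2D. \]
Thus $-D$, and with it $-7$, is a square modulo $p$. This is false for $p=3$ and for $p=5$.

So $Y$ satisfies all the hypotheses of Theorem~\ref{thm:obs}, which contradicts Step~2.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sat}]
Take $P=P_\varnothing$. The lower bound is Proposition~\ref{prop:lower}. For the upper bound, recall that $\eta$ bounds a disk that meets $R=J\#{-J}$ in three points. A band move along an arc in this disk removes two of the points. The result is a link that meets the disk once, and on such a link the satellite operation just ties in a local copy of $K_n$. Undoing the band move then gives $R\#K_n$. So there is a genus one cobordism from $P(K_n)$ to $R\#K_n$, and $\gs(P(K_n))\leq2$.
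\end{proof}

\section{Knots with diffeomorphic traces}\label{sec:trace}
A pattern $R\cup\eta$ is \emph{dualizable} if $R$ is isotopic to $S^1\times\{\mathrm{pt}\}$ in the zero-surgery $S^3_0(\eta)\cong S^1\times S^2$. The following is known \cite{Brakes,MP}; we include the short argument.

\begin{lemma}\label{lem:dual}
For every dualizable pattern $P=R\cup\eta$, there is a knot $R^*$ such that $X(P(K))$ is diffeomorphic to $X(R^*\#K)$ for all knots $K$. If $R$ is smoothly slice, then so is $R^*$.
\end{lemma}
\begin{proof}
View $S^3_0(\eta)$ as the boundary of $S^1\times B^3$, and let $\eta^*$ be the core of the surgery. Glue $S^1\times B^3$ to $B^4$ by identifying a neighborhood of $\eta^*$ with a $0$--framed neighborhood of $K$. The result is a 4--ball, in whose boundary $R$ appears as $P(K)$. Attaching a 2--handle along $R$ gives $X(P(K))$.

By hypothesis, this 2--handle cancels the 1--handle of $S^1\times B^3$. This leaves a 4--ball, in whose boundary $\eta^*$ is a knot $R^*$ that does not depend on $K$. So $X(P(K))$ consists of two 4--balls glued along neighborhoods of $R^*$ and $K$. Such a gluing amounts to a boundary connected sum followed by attaching a 2--handle along $R^*\#K$, for the appropriate orientation of $R^*$. The framing is zero because the intersection form vanishes.

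Taking $K=U$ gives $X(R)\cong X(R^*)$. The last claim follows, since a knot is smoothly slice if and only if its trace embeds smoothly in $S^4$.
\end{proof}

It remains to find a mild link that makes our pattern dualizable. This is where the precise choice of the word $\eta$ matters.

\begin{lemma}\label{lem:normal}
The element $\eta$ normally generates $\pi$.
\end{lemma}
\begin{proof}
Killing $\eta$ gives $y=mz$. Then $ym=mzm$, and $my=m(mzm)m^{-1}$. Since $(mzm)^2$ is central in the trefoil group $\langle m,z\rangle$, we get $(my)^2=(ym)^2$. The second relation of $\pi$ now gives $m=y$. So $z=1$, and hence $m=y=1$.
\end{proof}

\begin{prop}\label{prop:mild}
There is a mild link $\cL$ such that $J_\cL\cup\eta$ is dualizable.
\end{prop}
\begin{proof}
In $S^3_0(\eta)$, the knot $J$ is homotopic to $S^1\times\{\mathrm{pt}\}$, so it can be turned into that knot by crossing changes. We encode these by disjoint framed arcs $\alpha_1,\ldots,\alpha_k$ in $S^3\setminus\eta$ with endpoints on $J$. Each $\alpha_i$ thickens to a narrow disk that $J$ pierces twice, in opposite directions. The crossing change is $\pm1$--surgery on the boundary $\ell_i$ of this disk. The link $\cL=\ell_1\cup\cdots\cup\ell_k$ satisfies condition (1) of Definition~\ref{def:mild}, and $J_\cL\cup\eta$ is dualizable.

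Both properties persist if we change the framed arcs by an isotopy in $S^3_0(\eta)\setminus J$, in particular by sliding them over $\eta$. We use such changes to achieve condition (2).

A slide can multiply the homotopy class of an arc in $S^3\setminus J$ by any conjugate of $\eta^{\pm1}$. By Lemma~\ref{lem:normal}, slides can thus move an arc into any homotopy class relative to its endpoints. Let $C$ be a tubular neighborhood of $J$ from which we remove $J$ and one meridian disk away from the endpoints of the arcs. We place the base point in $C$, so that $\pi_1(C)=\langle m\rangle$. By slides, we arrange that the interior of each $\alpha_i$ can be homotoped into $C$ within $S^3\setminus J$. The $\ell_i$ are then null-homotopic in $S^3\setminus J$. Let $\Lambda$ be their linking matrix over $\Z[\pi]$.

Consider a crossing change between $\alpha_i$ and $\alpha_j$, where possibly $i=j$. The curve $\ell_i$ runs along $\alpha_i$ twice, in opposite directions, and the base paths of these two strands differ by a meridian of $J$. So the crossing change alters $\Lambda$ by
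\[ \pm(1-m)\,(gE_{ij}+g^{-1}E_{ji})\,(1-m^{-1}). \]
Here $E_{ij}$ is a matrix unit, and $g\in\pi$ is determined by the path from $\alpha_i$ to $\alpha_j$ that guides the crossing change. Every $g$ and both signs can be realized. Our arcs arise by isotopies and such crossing changes from arcs in $C$. Therefore,
\[ \Lambda=\Lambda_0(m)+(1-m)\,(\Xi+\overline{\Xi}^{\top})\,(1-m^{-1}) \]
for a Hermitian matrix $\Lambda_0$ over $\Z[m^{\pm1}]$ and some matrix $\Xi$ over $\Z[\pi]$.

Two crossing changes of opposite signs along parallel guiding paths cancel up to isotopy. If we first slide one of the two paths over $\eta$, they still cancel in $S^3_0(\eta)\setminus J$. By Lemma~\ref{lem:normal}, we may in this way add $(g-g')E_{ij}$ to $\Xi$, for any $g,g'\in\pi$. So we may replace $\Xi$ by any matrix with the same augmentation $\Xi_0$. We take
\[ \Xi=\Xi_0+(1-m)\,\Xi_1 \]
for an integer matrix $\Xi_1$. Then $\Lambda$ has entries in $\Z[m^{\pm1}]$, and
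\[ \Lambda(-1)=\Lambda_0(-1)+4(\Xi_0+\Xi_0^{\top})+8(\Xi_1+\Xi_1^{\top}). \]
Since $2$ is invertible modulo $15$, we can choose $\Xi_1$ so that $\Lambda(-1)$ is congruent to the identity matrix modulo $15$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:trace}]
Let $\cL$ be as in Proposition~\ref{prop:mild}. By the light bulb trick, tying a local knot into $S^1\times\{\mathrm{pt}\}\subset S^1\times S^2$ does not change its isotopy class. So $P_\cL$ is dualizable. Since $P_\cL(U)$ is ribbon, Lemma~\ref{lem:dual} provides a smoothly slice knot $R^*$ such that, for every $n$, the knots
\[ K=R^*\#K_n\qquad\text{and}\qquad K'=P_\cL(K_n) \]
have diffeomorphic traces. The knot $K$ is smoothly concordant to $K_n$, so $\gtop(K)=\gs(K)=1$. If $n\equiv2\pmod{15}$, then $\gtop(K')\geq2$ by Proposition~\ref{prop:lower}. The pairs obtained for different $n$ are distinguished by their determinants.
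\end{proof}

\end{document}
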